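\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\tw}{\operatorname{tw}}
\newcommand{\ta}{\operatorname{tree\text{-}\alpha}}

\title{Tree-independence dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in a hereditary class defined by finitely many forbidden induced subgraphs, complete bipartite graphs, subdivided walls and their line graphs are the only obstructions to bounded tree-independence number if and only if the class contains no large Pohoata--Davies arrays. This extends the tree-width dichotomy of Lozin and Razgon and its strengthening by Hajebi and Spirkl. We also prove the conjecture of Dallard et al.\ that forbidding an induced star and a planar induced minor bounds the tree-independence number.
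\end{abstract}

\section{Introduction}

A class of graphs is {\it hereditary} if deleting vertices never leads out of the class. Every such class can be described by a list of forbidden induced subgraphs, and it is {\it finitely defined} if the list can be chosen finite. Lozin and Razgon \cite{LR} determined the finitely defined classes of bounded tree-width. The list must contain four graphs: a complete graph, a complete bipartite graph, a {\it tripod} (a forest with at most three leaves per component) and the line graph of a tripod.

Complete graphs have large tree-width, but for many purposes they are harmless. The {\it tree-independence number} \cite{DMS,Yolov} takes this into account by measuring a bag of a tree decomposition by its independence number rather than by its size. By Ramsey's Theorem, a class has bounded tree-width precisely when its clique number and its tree-independence number are both bounded. Hajebi and Spirkl \cite{HS} recently strengthened the result of \cite{LR} in these terms. They showed that the tree-independence number is bounded once we forbid a complete bipartite graph, a tripod and the line graphs of all subdivisions of a wall.

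To see what lies beyond tripods, consider the class of graphs with no induced star $K_{1,d}$, where $d\ge 4$. It contains all subdivided walls and their line graphs, so its tree-independence number is unbounded, and the question is whether these graphs are the only reason. For graphs of bounded vertex degree this is a theorem of Korhonen \cite{Kor}. Dallard, Krnc, Kwon, Milani\v{c}, Munaro, \v{S}torgel and Wiederrecht \cite{DKK} conjectured that it remains true for $K_{1,d}$-free graphs. In other words, $K_{1,d}$-free graphs that exclude a fixed planar graph as an induced minor should have bounded tree-independence number. The conjecture has been verified for particular planar graphs (see \cite{BCKV,CHMW,HJ}). The best general bound, due to Chudnovsky, Czy\.{z}ewska, Pilipczuk and Rz\k{a}\.{z}ewski \cite{CCPR}, is polylogarithmic in the number of vertices.

The same question can be asked about any finitely defined class, and sometimes the answer is negative. The {\it arrays} of Pohoata and Davies have large tree-width, although they contain no large cliques, bicliques or walls. Alecu, Chudnovsky, Hajebi and Spirkl \cite{ACHS} proved that arrays decide the question for tree-width, that is, when the clique number is bounded. Results of this kind do not carry over automatically to graphs with large cliques. Indeed, Chudnovsky and Trotignon \cite{CT} constructed hereditary classes of unbounded tree-independence number in which tree-width is bounded by a function of the clique number.

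In the present paper, we answer the question for all finitely defined classes, with no restriction on cliques. We show that complete bipartite graphs, subdivided walls and their line graphs are the only obstructions to bounded tree-independence number in such a class if and only if the class contains no large arrays. In particular, the tripod in the theorem of Hajebi and Spirkl can be replaced by any forest of subdivided stars, and by no other graph. The main step is a version of Menger's Theorem for $K_{1,d}$-free graphs, which also yields the conjecture from \cite{DKK}. Section~\ref{sec:pre} collects the definitions and the known results that we use. The proofs are given in Section~\ref{sec:main}, and Section~\ref{sec:dis} contains remarks and open problems.

\section{Preliminaries}
\label{sec:pre}

Graphs are finite and simple. A graph is {\it $H$-free} if it has no induced subgraph isomorphic to $H$. We write $N(v)$ for the set of neighbours of a vertex $v$ and put $N[v]=N(v)\cup\{v\}$. For a set $U$ of vertices, $\alpha(U)$ is the independence number of $G[U]$, and $U$ is {\it connected} if $G[U]$ is. For a function $x$ on the vertices, $x(U)=\sum_{a\in U}x(a)$.

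Two sets of vertices {\it touch} if they share a vertex or are joined by an edge. Otherwise they are {\it anticomplete}. An {\it $A$-$B$-path} is a path with one end in $A$ and the other in $B$. A graph is {\it $s$-degenerate} if its vertices can be ordered so that each has at most $s$ later neighbours. An {\it induced minor} is obtained by deleting vertices and contracting edges.

\subsection{Tree decomposition}

A {\it tree decomposition} of $G$ assigns a set of vertices, called a {\it bag}, to each node of a tree. The bags containing any given vertex must form a non-empty subtree, and the ends of any edge must lie in a common bag. The {\it tree-width} $\tw(G)$ is the least $w$ such that some tree decomposition has all bags of size at most $w+1$. The {\it tree-independence number} $\ta(G)$ is the least $t$ such that some tree decomposition has $\alpha(B)\le t$ for all bags $B$. Deleting a set $X$ of vertices decreases it by at most $\alpha(X)$.

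We use two standard facts. First, if $\tw(G)<w$ and $Z\subseteq V(G)$, then there is a set $X$ of at most $w$ vertices such that each component of $G-X$ contains at most half of $Z$. Second, for any family of pairwise touching connected sets, every tree decomposition has a bag meeting all of them. We also need the following theorem of Chekuri and Chuzhoy.

\begin{theorem}\label{thm:CC}{\rm \cite{CC}}
Every graph of tree-width $t\ge 2$ has a subgraph of maximum degree at most $3$ and of tree-width $\Omega(t/\log^{O(1)}t)$.
\end{theorem}

An independent set $Z$ of size $8k$ is {\it $k$-linked} if, for every set $X$ with $\alpha(X)\le k$, some component of $G-X$ contains more than $6k$ vertices of $Z$. We denote the vertex set of this component by $\beta(X)$. Any two sets of the form $\beta(X)$ intersect. The next lemma is proved by a well-known argument (compare \cite{DFGKM}).

\begin{lemma}\label{lem:linked}
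If $k\ge1$ and $\ta(G)>9k$, then $G$ has a $k$-linked set.
\end{lemma}

\begin{proof}
Assume there is no such set. We show by induction on $|U|$ that whenever $R\subseteq U\subseteq V(G)$ and $\alpha(R)\le 8k$, the graph $G[U]$ has a tree decomposition with bags of independence number at most $9k$, one of which contains $R$. This is trivial if $\alpha(U)\le 8k$. Otherwise, enlarge $R$ until $\alpha(R)=8k$ and let $Z$ be a maximum independent set in $R$. Since $Z$ is not $k$-linked, there is a set $X\subseteq U$ with $\alpha(X)\le k$ such that every component $D$ of $G[U]-X$ contains at most $6k$ vertices of $Z$. At least $k$ vertices of $Z$ lie outside $D\cup X$, and they have no neighbours in $D$. Hence $\alpha(R\cap D)\le 7k$, and induction applies to $(R\cap D)\cup X\subseteq D\cup X$. It remains to attach the resulting decompositions to a new bag $R\cup X$.
\end{proof}

\subsection{Obstructions to bounded tree-width}

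By an {\it $r$-wall} we mean either a subdivision of the $r\times r$ hexagonal grid or the line graph of such a subdivision. Every $r$-wall contains induced $r'$-walls for all $r'<r$. Walls have bounded vertex degree and their tree-width grows with $r$, so their tree-independence number grows too. Also, $\ta(K_{r,r})=r$ \cite{DMS}.

\begin{theorem}\label{thm:Kor}{\rm \cite{Kor}}
For every $\Delta$ and every planar graph $H$, the graphs of maximum degree at most $\Delta$ with no induced minor isomorphic to $H$ have bounded tree-width.
\end{theorem}

An {\it $n$-array} consists of $n$ pairwise anticomplete induced paths and $n$ further, pairwise non-adjacent, vertices $x_1,\ldots,x_n$. Every $x_j$ has a neighbour in every path, and on each path all neighbours of $x_j$ precede all neighbours of $x_{j+1}$. A class is {\it clean} if, for every $r$, those of its graphs that contain no induced $K_r$, $K_{r,r}$ or $r$-wall have bounded tree-width.

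\begin{theorem}\label{thm:clean}{\rm \cite{ACHS}}
A finitely defined class is clean if and only if it contains $n$-arrays for only finitely many $n$.
\end{theorem}

\begin{theorem}\label{thm:single}{\rm \cite{AACHS}}
The class of $H$-free graphs is clean if and only if every component of $H$ is a subdivided star, i.e.\ a tree with at most one vertex of degree more than two.
\end{theorem}

Finally, we use the following result of Hajebi and Spirkl.

\begin{theorem}\label{thm:hit}{\rm \cite[Lemma 6.2]{HS}}
For all positive integers $r,p,q$, there is an integer $c(r,p,q)$ with the following property. Every family of non-empty sets of at most $p$ vertices in a $K_{r,r}$-free graph either has $q$ pairwise anticomplete members, or there is a set $X$ with $\alpha(X)\le c(r,p,q)$ that meets all its members.
\end{theorem}

We always choose this set $X$ inside the union of the family.

\section{Main result}
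\label{sec:main}

We first deal with $K_{1,d}$-free graphs and then reduce the general case to them.

\subsection{Graphs without an induced star}

Throughout this subsection $d\ge2$ is fixed, $k$ is a positive integer, and implicit constants depend only on $d$. In a $K_{1,d}$-free graph we have $\alpha(N[v])<d$ for every vertex $v$. Since $s$-degenerate graphs are $(s+1)$-colourable, this gives an observation that we apply many times.

\begin{lemma}\label{lem:deg}
If $G$ is $K_{1,d}$-free and $G[T]$ is $s$-degenerate, then $|N[v]\cap T|\le d(s+1)$ for every vertex $v$ of $G$.
\end{lemma}

Next we find a fractional flow that is light on every neighbourhood. Flows of this kind are used, with logarithmic losses, in \cite{CEL}. Here a Vitali-type covering argument avoids the loss.

\begin{lemma}\label{lem:frac}
Let $G$ be $K_{1,d}$-free and $A,B\subseteq V(G)$. Assume that $\alpha(X)>k$ for every set $X$ meeting all $A$-$B$-paths. Then the $A$-$B$-paths can be given non-negative weights, of total at least $k/(3d^2)$, so that $x(N[v])\le1$ for every vertex $v$, where $x(a)$ is the total weight of the paths containing $a$.
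\end{lemma}

\begin{proof}
We may assume that every component of $G$ meets $A$. Let $y$ be a non-negative function on $V(G)$, put $\ell(a)=y(N[a])$, and suppose that $\ell(V(P))\ge1$ for every $A$-$B$-path $P$. By linear programming duality, it suffices to show that $y(V(G))\ge k/(3d^2)$.

Let $\delta(a)$ be the minimum of $\ell(V(P))$ over the paths $P$ from $A$ to $a$, and let $J_a$ be the interval $[\delta(a)-\ell(a),\delta(a)]$. If $a$ and $b$ are adjacent, then $\delta(a)-\ell(a)\le\delta(b)$ and vice versa, so $J_a$ and $J_b$ intersect. We have $0\in J_a$ for $a\in A$ and $\delta(b)\ge1$ for $b\in B$. Therefore, for each $\theta\in(0,1)$ the set $X_\theta=\{a:\theta\in J_a\}$ meets all $A$-$B$-paths.

Choose a maximal independent set $I$ greedily, in order of decreasing $\ell$. Every vertex $a$ lies in $N[u]$ for some $u\in I$ with $\ell(u)\ge\ell(a)$. Then $J_a$ is contained in the interval $J'_u$ obtained by extending $J_u$ by $\ell(u)$ on both sides. Hence $k<\alpha(X_\theta)\le d\,|\{u\in I:\theta\in J'_u\}|$. Integrating over $\theta$, we obtain $k\le 3d\sum_{u\in I}y(N[u])\le 3d^2y(V(G))$.
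\end{proof}

The central result of the paper turns this flow into disjoint paths.

\begin{theorem}\label{thm:menger}
There is a constant $C=C(d)$ with the following property. Let $G$ be $K_{1,d}$-free and $A,B\subseteq V(G)$, and assume that $\alpha(X)>k$ for every set $X$ meeting all $A$-$B$-paths. Then $G$ has an induced subgraph of maximum degree at most $C$ that contains at least $k/C$ vertex-disjoint $A$-$B$-paths.
\end{theorem}

The proof is an iterated rounding in the spirit of Beck and Fiala \cite{BF}. We push the flow along circulations until its support has bounded degree. To have enough circulations, we let paths switch at certain vertices, called hubs. To stop the flow from accumulating in a neighbourhood, we impose linear conditions on the circulations. There are too many neighbourhoods to give each its own condition, so we control them in groups by an exponential potential, as in the discrepancy algorithm of Levy, Ramadas and Rothvoss \cite{LRR}.

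\begin{proof}
We build a network with a source, a sink and two nodes $a^-,a^+$ for each vertex $a$ of $G$. It has an arc from $a^-$ to $a^+$, {\it labelled} $a$. It also has unlabelled arcs from $a^+$ to $b^-$ whenever $a$ and $b$ are adjacent, from the source to $a^-$ for $a\in A$, and from $b^+$ to the sink for $b\in B$. Halving the weights in Lemma~\ref{lem:frac} gives a flow $f$ of value $\varphi\ge k/(6d^2)$ with at most $1/2$ on each arc. If $x_0(a)$ is the flow on the arc labelled $a$, then $x_0(N[v])\le1/2$ for all $v$.

We modify the network and the flow in a sequence of {\it phases}, keeping the value $\varphi$ and keeping $0\le f\le 1$. An arc $e$ is {\it fractional} if $0<f(e)<1$, and only fractional arcs will be altered. A vertex of $G$ is {\it open} if it labels a fractional arc. For any vertex $v$, let $o(v)$ be the number of open vertices in $N[v]$. The set of open vertices can only shrink, so $o(v)$ never increases.

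\medskip
{\it Hubs.} Some vertices of $G$ will be declared {\it hubs}. A hub $u$ is {\it live} as long as $o(u)>4d$. Before each phase we apply the following rules for as long as possible.
\begin{itemize}
\item If $a$ is open, $o(a)>4d$ and $N[a]$ contains no live hub, then $a$ becomes a hub and we add a new node $a^*$ to the network.
\item Suppose a fractional arc labelled $a$ is not incident with the node of any live hub, while $N[a]$ contains a live hub $u$. Then we subdivide the arc by $u^*$. Both new arcs keep the label, the direction and the flow.
\end{itemize}
Let $W$ be the set of open vertices $a$ such that $N[a]$ contains a live hub. By the first rule, $W$ includes every open vertex $a$ with $o(a)>4d$. Put $h=d(4d+1)$. The {\it depth} of an arc is the number of subdivisions that led to it. A {\it circulation} is a real function on the arcs that is conserved at every node, including the source and the sink.

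\begin{claim}\label{cl:hubs}
Every set $N[v]$ contains at most $h$ hubs, and every arc has depth at most $h$. At the start of a phase, the circulations supported on fractional arcs form a space of dimension at least $|W|/4$.
\end{claim}

\begin{proof}
A neighbour of a hub $u$ can become a hub only when it is open and $u$ is no longer live. So the live hubs form an independent set, and the set of all hubs induces a $4d$-degenerate graph. The first bound now follows from Lemma~\ref{lem:deg}. An arc incident with $u^*$ is not subdivided while $u$ is live. Hence the subdivisions leading to an arc labelled $a$ use distinct hubs in $N[a]$, which gives the second bound.

Assume $W\ne\emptyset$ and consider the multigraph formed by the fractional arcs. The dimension in question equals its number of components plus the sum of $(\deg(\nu)-2)/2$ over its nodes $\nu$. By conservation of flow, only the source and the sink can have degree one, and their contribution is offset by one component. So the dimension is at least the sum of $(\deg(u^*)-2)/2$ over the live hubs $u$. By the second rule, these degrees add up to at least $|W|$. Each live hub has more than $4d$ vertices of $W$ in its closed neighbourhood, and each vertex is counted fewer than $d$ times. So there are at most $|W|/4$ live hubs, and the dimension is at least $|W|/2-|W|/4$.
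\end{proof}

In particular, a vertex labels at most $2^h$ arcs. We define the {\it weight} of a vertex $a$ as
\[
x(a)=\sum_{e\text{ labelled }a}2^{-\operatorname{depth}(e)}f(e).
\]
Initially $x=x_0$, and subdivisions do not change $x$.

\medskip
{\it Levels.} Let $n_0$ be a power of two, sufficiently large in terms of $d$. From now on, $n$ ranges over the powers of two that are at least $n_0$. An open vertex $a$ has {\it level $n$} if $(n/2)^{15}<o(a)\le n^{15}$, and it is {\it high} if it has a level. High vertices belong to $W$. The process stops as soon as no vertex is high.

Let $T_n$ be the set of vertices that have had level $n$ so far. When a vertex $a$ enters $T_n$, it satisfies $o(a)\le n^{15}$, and all vertices entering later are open. Thus $G[T_n]$ is $(n^{15}-1)$-degenerate, and by Lemma~\ref{lem:deg},
\begin{equation}\label{eq:T}
|N[v]\cap T_n|\le dn^{15}\quad\text{for every vertex }v.
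\end{equation}
Let $z_n(a)$ be the net change of $x(a)$ over the phases in which $a$ has had level $n$. A vertex $a$ of level $n$ is {\it heavy} if $x(a)\ge n^{-14}$.

\medskip
{\it Pools.} The following construction is carried out for each $n$ separately. Put $\tau=n^{11}/(8d^3)$. From time to time we create a subset $P$ of $T_n$, called a {\it pool}, and at that moment we fix the sets
\[
Y_P=\{a\text{ open}:|N[a]\cap P|\ge\tau/d\},\qquad
V_P=\{v\text{ open}:N[v]\cap P\ne\emptyset\}.
\]
For each $v\in V_P$ we keep a set $R(P,v)$, initially empty. Each vertex $v$ also keeps a list, initially empty, and may {\it adopt} pools.

Before each phase we examine the vertices entering $T_n$, one at a time. For such a vertex $a$ and for each open $v\in N[a]$, we do the following. If $a\in Y_P$ for a pool $P$ adopted by $v$, we add $a$ to $R(P,v)$ for one such $P$. Otherwise, we add $a$ to the list of $v$. When this list $L$ reaches size $n^{13}$, the vertex $v$ adopts an existing or a new pool $P$ with $|P\cap L|\ge\tau$, and the list is emptied. Note that $v\in V_P$ in this case.

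\begin{claim}\label{cl:pools}
The pools can be chosen so that
\begin{itemize}
\item[(a)] $|V_P|\le n^{28}$ and $|Y_P|\le 8d^4n^{17}$ for every pool $P$,
\item[(b)] every vertex lies in at most $32d^7n^6$ of the sets $Y_P$,
\item[(c)] every vertex $v$ adopts fewer than $d$ pools, and hence at most $dn^{13}$ vertices are ever added to its list.
\end{itemize}
\end{claim}

\begin{proof}
Call an edge of $G$ {\it old} if its ends lie in a common pool, and {\it new} otherwise. Every pool we create will have at most $n^{13}$ vertices, each incident with at least $n^{13}/(4d)$ edges inside the pool that were new just before. By (\ref{eq:T}), every vertex then lies in at most $4d^2n^2$ pools.

Let $L$ be a full list. Since $\alpha(L)<d$, Tur\'an's Theorem shows that $G[L]$ has at least $n^{26}/(2d)$ edges. If at least half of them are new, then the new edges contain a subgraph of minimum degree at least $n^{13}/(4d)$. We make its vertex set a pool, and its size exceeds $\tau$. Otherwise, some vertex is incident with at least $n^{13}/(2d)$ old edges of $G[L]$. One of the at most $4d^2n^2$ pools containing this vertex then contains at least $\tau$ vertices of $L$.

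When $P$ is created, each $a\in P$ satisfies $o(a)\le n^{15}$. Therefore, $|V_P|\le n^{28}$ and $|Y_P|\le n^{28}d/\tau$, which is (a). For any vertex $a$, the sum of $|N[a]\cap P|$ over all pools is at most $dn^{15}\cdot4d^2n^2$. Dividing by $\tau/d$ gives (b).

Suppose $v$ adopts pools $P_1,\ldots,P_d$, with full lists $L_1,\ldots,L_d$. If $i<j$, then a vertex $a\in L_j$ was open when $P_i$ was created and does not belong to $Y_{P_i}$. So $|N[a]\cap P_i|<\tau/d$. We can therefore choose $a_i\in P_i\cap L_i$ for $i=d,d-1,\ldots,1$ in turn, each outside the closed neighbourhoods of those already chosen. This contradicts $\alpha(N[v])<d$ and proves (c).
\end{proof}

\medskip
{\it Phases.} A pool $P$ constructed for level $n$ is {\it active} if at least $n^{13}$ vertices of $Y_P$ have level $n$ or higher. An inactive pool never becomes active again. The {\it potential} of $P$ is
\[
g_P=\ln\sum_{v\in V_P}\exp\bigl(n\,z_n(R(P,v))\bigr)-n^{11}\sum_{a\in Y_P}z_n(a)^2 .
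\]
During a phase, the terms fractional, level, heavy and active refer to the start of the phase. We call a flow {\it admissible} if it satisfies the following conditions, where $x$ and $z_n$ are updated according to that flow.
\begin{itemize}
\item[(A1)] It takes values in $[0,1]$ and differs from the current flow by a circulation. This circulation vanishes on non-fractional arcs and on arcs labelled by heavy vertices.
\item[(A2)] $x(a)\le n^{-14}$ for every $n$ and every non-heavy vertex $a$ of level $n$.
\item[(A3)] $g_P\le28\ln n$ for every $n$ and every active pool $P$ of level $n$.
\end{itemize}
The current flow is admissible. Indeed, a new pool satisfies (A3) by Claim~\ref{cl:pools}(a), and adding a vertex $a$ to $R(P,v)$ does not change $g_P$, because $z_n(a)=0$ at that moment. The admissible flows form a compact set. A phase consists in replacing the current flow by an admissible one that maximizes $\sum_e f(e)^2$.

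\begin{claim}\label{cl:load}
At the start of every phase and for every open vertex $v$, the total weight of the high vertices in $N[v]$ is at most $1$.
\end{claim}

\begin{proof}
While a vertex $a$ has level $n$, its weight either stays constant or stays in $[0,n^{-14}]$. Hence $|z_n(a)|\le n^{-14}$. Let $P$ be a pool of level $n$ adopted by $v$. At the end of any phase in which $P$ is active, (A3) and Claim~\ref{cl:pools}(a) give
\[
n\,z_n(R(P,v))\le 28\ln n+n^{11}|Y_P|\,n^{-28}\le28\ln n+8d^4 .
\]
Once $P$ is inactive, $z_n$ can change on fewer than $n^{13}$ vertices of $Y_P$. This adds at most $2/n$ to $z_n(R(P,v))$. Thus $z_n(R(P,v))\le O(\ln n/n)$ at all times.

The vertex $v$ has been open all along. So each vertex of $N[v]\cap T_n$ was added either to exactly one set $R(P,v)$ or to the list of $v$. By Claim~\ref{cl:pools}(c), $z_n(N[v])\le O(\ln n/n)$. As $n$ ranges over powers of two and $n_0$ is large, $\sum_n z_n(N[v])\le1/2$.

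Now put $y=x_0+\sum_n z_n$, so that $y(N[v])\le1$. A vertex $a$ is high during an initial sequence of phases, possibly empty. Hence $y(a)$ is a past or present value of $x(a)$, and so it is non-negative. For high vertices it is the present value, and the claim follows.
\end{proof}

\begin{claim}\label{cl:progress}
In every phase, either some fractional arc reaches $0$ or $1$, or for some $n$ a non-heavy vertex of level $n$ reaches weight $n^{-14}$.
\end{claim}

\begin{proof}
Assume that neither happens for the flow $f$ chosen in the phase. We will find a non-zero circulation $\xi$ such that $f+\varepsilon\xi$ and $f-\varepsilon\xi$ are both admissible for small $\varepsilon>0$. This contradicts the choice of $f$, since the sum of squares is strictly convex. We take $\xi$ supported on fractional arcs and impose linear conditions of two kinds.

First, $\xi$ must vanish on the arcs labelled by heavy vertices. An open vertex $a\notin W$ has $o(a)\le4d$, so by Lemma~\ref{lem:deg} a closed neighbourhood contains at most $4d^2$ such vertices. Hence the closed neighbourhood of a vertex of level $n$ contains at least $n^{15}/2^{16}$ vertices of $W$. On the other hand, by Claim~\ref{cl:load}, the closed neighbourhood of a vertex of $W$ contains at most $n^{14}$ heavy vertices of level $n$. So there are at most $2^{16}|W|/n$ heavy vertices of level $n$. Each labels at most $2^h$ arcs, which gives $O(|W|/n)$ conditions.

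Second, let $P$ be an active pool of level $n$. Regard $g_P$ as a function of the restriction of $z_n$ to $Y_P$. Let $\rho_v$ be the characteristic vector of $R(P,v)$, and let $\lambda$ be the probability distribution on $V_P$ with $\lambda_v$ proportional to $\exp(n\,z_n(R(P,v)))$, evaluated at $f$. Put $M=n^2\sum_v\lambda_v\rho_v\rho_v^{\mathsf T}$. The second derivative of $g_P$ in a direction $\zeta$ is at most
\[
\zeta^{\mathsf T}M\zeta-2n^{11}\|\zeta\|^2 .
\]
The matrix $M$ is positive semidefinite, and by (\ref{eq:T}) its trace is at most $dn^{17}$. So at most $dn^6$ of its eigenvalues exceed $n^{11}$.

Let $\zeta$ be the change of $z_n$ on $Y_P$ caused by $\xi$. It depends linearly on $\xi$. We require $\zeta$ to be orthogonal to the gradient of $g_P$ and to the eigenvectors with eigenvalues exceeding $n^{11}$. Then either $\zeta=0$, or $g_P$ has zero first derivative and negative second derivative along $\zeta$. In both cases $g_P$ does not increase under a small move in either direction. This takes at most $dn^6+1$ conditions per pool. By Claim~\ref{cl:pools}(b), there are at most $32d^7n^6|W|/n^{13}$ active pools of level $n$. So again we have $O(|W|/n)$ conditions.

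Summing over $n$ gives $O(|W|/n_0)$ conditions in total, which is less than $|W|/4$. By Claim~\ref{cl:hubs}, a non-zero circulation $\xi$ satisfies all of them. By our assumption, the inequalities in (A2) and the bounds on the fractional arcs are strict at $f$, so small moves along $\xi$ preserve them as well.
\end{proof}

Only finitely many arcs are ever created, and the second event in Claim~\ref{cl:progress} occurs at most once for each vertex and level. Therefore, the process stops.

Let $U$ consist of the hubs and of the labels of the arcs with positive final flow. By (A1) and (A2), the flow on an arc labelled by a high vertex either does not change or is at most $2^hn_0^{-14}$. So it does not reach $1$ while the vertex is high. Consequently, every vertex labelling an arc with positive final flow was, at some moment, open but not high. As in the proof of (\ref{eq:T}), such vertices induce an $n_0^{15}$-degenerate graph. By Lemma~\ref{lem:deg} and Claim~\ref{cl:hubs}, the maximum degree of $G[U]$ is at most $D=d(n_0^{15}+1)+h$.

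Finally, let $X\subseteq U$ meet all $A$-$B$-paths of $G[U]$. Consider a directed path from the source to the sink along arcs with positive flow. The labels and hubs that it visits form a walk from $A$ to $B$ in $G[U]$, so one of them is in $X$. Every arc incident with $u^*$ is labelled by a vertex of $N[u]$. Hence the path uses an arc whose label is a vertex of $U$ in $X$ or adjacent to $X$. There are at most $2^h(D+1)|X|$ such arcs, each carrying at most $1$. Thus $|X|\ge\varphi/(2^h(D+1))$, and Menger's Theorem in $G[U]$ completes the proof with $C=6d^22^h(D+1)$.
\end{proof}

We now pass from disjoint paths to tree-width.

\begin{theorem}\label{thm:star}
There is a constant $\Delta=\Delta(d)$ such that every $K_{1,d}$-free graph $G$ with $\ta(G)>9k$, where $k\ge2$, has an induced subgraph of maximum degree at most $\Delta$ and of tree-width $\Omega(k/\log^{O(1)}k)$.
\end{theorem}

\begin{proof}
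We may assume that $k$ is large. The first step is the cut-matching game \cite{KRV}, analysed by means of entropy as in \cite{KKOV}.

\begin{claim}\label{cl:game}
$G$ has an induced subgraph of maximum degree $O(\log k)$ and of tree-width $\Omega(k/\log k)$.
\end{claim}

\begin{proof}
Let $Z$ be a $k$-linked set, which exists by Lemma~\ref{lem:linked}. With $C$ from Theorem~\ref{thm:menger}, put $q=\lceil k/C\rceil$, $s=\lfloor32C\ln(8k)\rfloor+1$ and $w=\lfloor q/(2s)\rfloor$. We construct sets $U_1,U_2,\ldots$, each inducing a graph of maximum degree at most $C$. In each $G[U_i]$ we choose $q$ disjoint paths whose ends form a matching $M_i$ on $Z$. Let $H_i=G[Z\cup U_1\cup\ldots\cup U_i]$. By Lemma~\ref{lem:deg}, $H_i$ has maximum degree $O(i+1)$. So it suffices to show that $\tw(H_i)\ge w$ for some $i<s$.

Each $b\in Z$ carries a probability distribution $\mu_b$ on $Z$, initially concentrated at $b$. When $M_i$ is constructed, we replace both $\mu_b$ and $\mu_{b'}$ by their average, for every $bb'\in M_i$.

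Suppose that $i<s$ and $\tw(H_i)<w$. Then some set $X$ of at most $w$ vertices leaves at most $4k$ vertices of $Z$ in each component of $H_i-X$. By grouping the components and the vertices of $X$, we partition $Z$ into sets $A,B$ of size at least $2k$ such that $X$ meets all $A$-$B$-paths of $H_i$. Each of $M_1,\ldots,M_i$ has at most $w$ edges between $A$ and $B$. Therefore,
\begin{equation}\label{eq:mix}
\sum_{b\in A}\mu_b(B)+\sum_{b\in B}\mu_b(A)\le iw\le q/2,
\end{equation}
because averaging along such an edge increases the left side by at most $1$, and averaging along other edges does not change it.

For every set $X'$ with $\alpha(X')\le k$, the component $\beta(X')$ meets both $A$ and $B$. So Theorem~\ref{thm:menger} provides $U_{i+1}$ and a matching $M_{i+1}$ of size $q$ between $A$ and $B$. For $bb'\in M_{i+1}$ with $b\in A$, the total variation distance $\delta$ between $\mu_b$ and $\mu_{b'}$ is at least $1-\mu_b(B)-\mu_{b'}(A)$. By (\ref{eq:mix}), the mean of $\delta$ over $M_{i+1}$ is at least $1/2$. By Pinsker's inequality, averaging the two distributions increases the sum of their entropies by at least $\delta^2$. Hence the total entropy grows by at least $q/4$. This cannot happen $s$ times, since the total entropy lies between $0$ and $8k\ln(8k)$.
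\end{proof}

To make the degree constant, we repeatedly contract, sparsify and uncontract, following an idea of Korhonen \cite{Kor}. Let $V_0$ induce the subgraph from Claim~\ref{cl:game}, and define $c_j=d(8(c_1+\ldots+c_{j-1})+1)$, so that $c_1=d$. For $j=1,\ldots,d$, we construct sets $V_j,I_j\subseteq V_{j-1}$ and a map $\psi_j:V_{j-1}\to I_j$ such that
\begin{itemize}
\item $|N[b]\cap I_j|\le c_j$ for every vertex $b$,
\item each $u\in I_j$ is the image of at most four vertices of $V_j$.
\end{itemize}

In round $j$, call an edge of $G[V_{j-1}]$ {\it blocked} if its ends can be named $a$ and $b$ so that $b\in N[\psi_i(a)]$ for some $i<j$. For a given $b$, there are at most $4(c_1+\ldots+c_{j-1})$ such vertices $a$. So the blocked edges form an $8(c_1+\ldots+c_{j-1})$-degenerate graph. Let $I_j$ be a maximal subset of $V_{j-1}$ spanning only blocked edges. The first property follows from Lemma~\ref{lem:deg}. Put $\psi_j(a)=a$ for $a\in I_j$. For any other $a\in V_{j-1}$, let $\psi_j(a)$ be a vertex of $I_j$ joined to $a$ by an edge that is not blocked.

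Contract each set $\psi_j^{-1}(u)$ to a single vertex. These sets are connected and have size $O(\log k)$, so the tree-width decreases by a factor $O(\log k)$ at most. By Theorem~\ref{thm:CC}, the contracted graph has a subgraph $Q$ of maximum degree at most $3$ whose tree-width is smaller by at most a polylogarithmic factor. For each edge of $Q$ choose a corresponding edge of $G$, and let $V_j$ consist of $I_j$ and the ends of the chosen edges. Then the second property holds, and $Q$ is a minor of $G[V_j]$.

After $d$ rounds, $G[V_d]$ has tree-width $\Omega(k/\log^{O(1)}k)$. Suppose a vertex $a\in V_d$ lies in none of the sets $I_j$. For $i<j$, the edge between $a$ and $\psi_j(a)$ was not blocked in round $j$, so $\psi_j(a)\notin N[\psi_i(a)]$. Then $a,\psi_1(a),\ldots,\psi_d(a)$ induce a $K_{1,d}$, which is impossible. Thus $V_d\subseteq I_1\cup\ldots\cup I_d$, and we can take $\Delta=c_1+\ldots+c_d$.
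\end{proof}

Together, Theorems~\ref{thm:star} and~\ref{thm:Kor} prove the conjecture from \cite{DKK}.

\begin{cor}\label{cor:conj}
For every $d$ and every planar graph $H$, the $K_{1,d}$-free graphs with no induced minor isomorphic to $H$ have bounded tree-independence number.
\end{cor}

\subsection{Graphs without arrays}

Now we allow large induced stars. Let $G$ be a graph with a fixed $k$-linked set, and let $1\le b\le k$. A connected set $S$ is {\it $b$-small} if there is a set $X$ with $\alpha(X)\le b$ such that $S$ is disjoint from $X\cup\beta(X)$. We call $X$ a {\it guard} of $S$. A vertex $v$ is {\it $b$-wild} if $\{v\}$ is not $b$-small. In other words, $v\in\beta(X)$ whenever $\alpha(X)\le b$ and $v\notin X$. The next lemma shows that only the stars formed by wild vertices matter.

\begin{lemma}\label{lem:transfer}
For every $b$ there is an $\omega$, and for every $b$ and $w$ there is a $k\ge b$, such that the following holds. Let $G$ have a $k$-linked set, let $X_0$ be a set with $\alpha(X_0)\le b$, and let $Y$ be the set of $b$-wild vertices outside $X_0$. If $\alpha(N[y]\cap Y)\le b$ for all $y\in Y$, then $G$ has an induced subgraph of clique number at most $\omega$ and of tree-width at least $w$.
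\end{lemma}

\begin{proof}
We write `small' for `$b$-small'. Let $S$ be small with guard $X$. A connected set that touches $S$ and avoids $X$ lies in the same component of $G-X$ as $S$, and so it is small too. Hence
\begin{equation}\label{eq:guard}
\text{every connected set that touches $S$ and is not small meets $X$.}
\end{equation}

A {\it piece} is either a small set disjoint from $X_0$ or a set $\{y\}$ with $y\in Y$. Small sets are disjoint from $Y$, and every vertex outside $X_0$ forms a piece. We fix a guard for each small piece, and we let $N[y]\cap Y$ be the guard of $\{y\}$.

We define a graph $\Gamma$. Its vertices are the connected sets that are not small and are unions of at most two pieces. Two such sets $T,T'$ are adjacent if $T\cap Y$ touches $T'\cap Y$, or $T\setminus Y$ touches $T'\setminus Y$. In particular, intersecting sets are adjacent.

For each vertex $T$ of $\Gamma$, fix a representation by at most two pieces and let $X(T)$ be the union of their guards. Then $\alpha(X(T))\le2b$. By (\ref{eq:guard}) and the choice of guards, $T$ and all its neighbours in $\Gamma$ meet $X(T)$. Given pairwise non-adjacent neighbours of $T$, pick a vertex of $X(T)$ in each. The picked vertices are distinct, those in $Y$ form an independent set, and so do those outside $Y$. Therefore, $\Gamma$ is $K_{1,4b+1}$-free.

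\begin{claim}\label{cl:gamma}
If $k\ge b+2bt$, then $\ta(\Gamma)>t$.
\end{claim}

\begin{proof}
Suppose $\Gamma$ has a tree decomposition with bags of independence number at most $t$. For a bag $\mathcal B$, let $X_{\mathcal B}$ be the union of $X_0$ and of the sets $X(T)$, where $T$ runs over a maximal independent subset of $\mathcal B$. Then $\alpha(X_{\mathcal B})\le k$, and every member of $\mathcal B$ meets $X_{\mathcal B}$. Let $D=\beta(X_{\mathcal B})$, and let $\Gamma_{\mathcal B}$ be the set of vertices of $\Gamma$ that are subsets of $D$. It is disjoint from $\mathcal B$.

The set $D$ is connected and has more than one vertex. It is not small, since it meets every set $\beta(X)$. Start with the two ends of any edge of $G[D]$ and add vertices of $D$ one at a time, preserving connectedness, until the set is not small. The result is a union of two pieces. So every edge of $G[D]$ lies in a member of $\Gamma_{\mathcal B}$, and it follows that $\Gamma_{\mathcal B}$ is connected in $\Gamma$.

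Any two sets $\beta(X_{\mathcal B})$ intersect, so the sets $\Gamma_{\mathcal B}$ pairwise touch in $\Gamma$. Hence some bag $\mathcal B$ meets all of them, including $\Gamma_{\mathcal B}$ itself. This is a contradiction.
\end{proof}

Let $\Delta=\Delta(4b+1)$. By Claim~\ref{cl:gamma} and Theorem~\ref{thm:star}, for large $k$ the graph $\Gamma$ has an induced subgraph $\Gamma'$ of maximum degree at most $\Delta$ and of tree-width at least $(\Delta+1)(w+1)$. For each edge $TT'$ of $\Gamma'$, mark a vertex in $T$ and a vertex in $T'$ that are equal or adjacent. In each vertex $T$ of $\Gamma'$, choose a non-empty connected subset $T^\circ$ that contains the vertices marked in $T$ and is a union of at most $\Delta$ induced paths. Let $G'$ be the subgraph of $G$ induced by the union of the sets $T^\circ$.

Let $K$ be a clique of $G'$. The vertices of $\Gamma'$ meeting $K\cap Y$ are pairwise adjacent, so there are at most $\Delta+1$ of them, and the same holds for $K\setminus Y$. Each $T^\circ$ contains at most $2\Delta$ vertices of $K$. So we can take $\omega=4\Delta(\Delta+1)$.

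Finally, take a tree decomposition of $G'$ and replace each bag by the set of all $T$ such that $T^\circ$ meets it. This gives a tree decomposition of $\Gamma'$. Every vertex of $G'$ lies in at most $\Delta+1$ sets $T^\circ$, so $\tw(\Gamma')+1\le(\Delta+1)(\tw(G')+1)$. Hence $\tw(G')\ge w$.
\end{proof}

To verify the hypothesis of Lemma~\ref{lem:transfer}, we need some simple properties of $K_{r,r}$-free graphs. Part (c) below is close to \cite[Theorem 3]{LR} and \cite[Lemma 4.4]{HS}. By a {\it $(p,q)$-family} we mean a family of at least $q$ pairwise anticomplete non-empty sets, each of at most $p$ vertices.

\begin{lemma}\label{lem:kst}
Let $r,p,\ell$ be positive integers and $\varepsilon>0$. There are $m$ and $q$ such that the following statements hold in every $K_{r,r}$-free graph $G$.
\begin{itemize}
\item[(a)] Members of two $(p,q)$-families, chosen uniformly and independently, touch with probability less than $\varepsilon$.
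\item[(b)] Given at most $\ell$ $(p,q)$-families, not necessarily distinct, one can choose a member of each so that the chosen sets are pairwise anticomplete.
\item[(c)] If there are $m$ pairwise non-adjacent vertices, every two of which are joined by induced paths whose interiors form a $(p,q)$-family, then $G$ contains an induced $r$-wall.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write each set as a sequence of length $p$, with repetitions if necessary. Within a family, the $i$-th entries are distinct and form an independent set. The edges between two independent sets contain no $K_{r,r}$. So, by the K\H{o}v\'ari--S\'os--Tur\'an Theorem \cite{KST}, the proportion of equal or adjacent pairs tends to zero as $q$ grows. It remains to sum over the $p^2$ pairs of positions.

(b) Choose the members at random and apply (a) with $\varepsilon=1/\ell^2$.

(c) Let $s$ be the number of vertices of the $r\times r$ hexagonal grid, and put $\eta=1/(3s^3)$. Choose $m\ge\max\{s,3\}$ so that (a) holds with $m$ and $\eta$ in place of $q$ and $\varepsilon$. Let $v_1,\ldots,v_m$ be the given vertices. If $q$ is large, then by (b) we can choose one interior $P_{ij}$ for each pair $v_i,v_j$ so that these sets are pairwise anticomplete.

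Apply (a) to the sets $P_{ij}$ and the sets $\{v_l\}$. For random distinct $i,j,l$, the vertex $v_l$ touches $P_{ij}$ with probability less than $\eta m/(m-2)\le3\eta$. So some set of $s$ indices contains no such triple. The corresponding vertices and paths induce a subdivision of $K_s$ in which every edge is subdivided, and this graph contains an induced $r$-wall.
\end{proof}

In the next proof, the way an array is built from a locally induced walk is taken from \cite{ACHS}.

\begin{lemma}\label{lem:wild}
Let $F$ be a finite set of graphs such that every sufficiently large array contains a member of $F$ as an induced subgraph, and let $r$ be a positive integer. There is an integer $b$ with the following property. Let $G$ be a graph with no induced $K_{r,r}$ or $r$-wall, such that every member of $F$ has a component that is not an induced subgraph of $G$. If $G$ has a $k$-linked set with $k\ge b$, then there is a set $X_0$ satisfying the hypothesis of Lemma~\ref{lem:transfer}.
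\end{lemma}

\begin{proof}
Choose $p\ge2$ so that every graph in $F$ has at most $p$ vertices. Let $m$ and $q$ be given by Lemma~\ref{lem:kst}, with $2p$ in place of $p$ and with $\ell=p$. Using the constants of Theorem~\ref{thm:hit}, we define
\[
c_0=\max\{m,c(r,2p,q)\},\quad c_1=2^pc(r,p,q),\quad b=c_0+c_1+c(r,p,2)+1 .
\]
If the set of $b$-wild vertices has independence number less than $m$, we take it as $X_0$. Otherwise, choose $m$ pairwise non-adjacent $b$-wild vertices. By Lemma~\ref{lem:kst}(c) and Theorem~\ref{thm:hit}, there are two of them, $y_1$ and $y_2$, and a set $X_0$ with $\alpha(X_0)\le c_0$ that avoids $y_1,y_2$ and meets all induced paths between them with at most $2p$ internal vertices. From now on, distances are measured in $G_1=G-X_0$. The distance between $y_1$ and $y_2$ is more than $2p$.

Fix a vertex $v$ of $G_1$. The {\it pattern} of a sequence of vertices is the binary word recording which of them are adjacent to $v$. A non-zero word of length $p$ is {\it frequent} if it is the pattern of $q$ pairwise anticomplete induced paths in $G_1-v$. By Theorem~\ref{thm:hit}, there is a set $X_v$ with $\alpha(X_v)\le c_1$ that meets all induced $p$-vertex paths of $G_1-v$ whose pattern is non-zero and not frequent. It does not contain $v$, and it lies within distance $p$ of $v$. Let $G_2=G_1-v-X_v$.

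\begin{claim}\label{cl:walk}
$G_2$ has no walk in which every $p$ consecutive vertices form an induced path and whose pattern is non-zero and begins and ends with $p$ zeros.
\end{claim}

\begin{proof}
Let $\pi$ be the pattern of such a walk. Take $n$ paths, each divided into $n$ consecutive segments of $|\pi|$ vertices. Join a new vertex $x_j$ to the $j$-th segment of every path according to $\pi$. This is an $n$-array, so for large $n$ it contains an induced copy of some $H\in F$. We show that every component $Q$ of this copy is isomorphic to an induced subgraph of $G$, contrary to our assumption.

The vertices $x_j$ are at pairwise distance more than $p$ in the array, so $Q$ contains at most one of them. If it contains none, then $Q$ is a path on at most $p$ vertices, and such a path is induced in the walk. Suppose $Q$ contains $x_j$. Each component of $Q-x_j$ is a path with a neighbour of $x_j$, so it lies within $p$ consecutive vertices of a $j$-th segment. The corresponding $p$ vertices of the walk avoid $X_v$, so their pattern is frequent. By Lemma~\ref{lem:kst}(b), we can choose pairwise anticomplete induced paths of $G_1-v$ with these patterns, one for each component of $Q-x_j$. Suitable subpaths of them, together with $v$, induce a copy of $Q$.
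\end{proof}

Suppose that $v$ has a $b$-wild neighbour $u$ in $G_2$. Let $y\in\{y_1,y_2\}$ be at distance more than $p$ from $v$. Then $y$ belongs to $G_2$, and its distance from $u$ is at least $p$. For an induced path from $u$ to $y$ in $G_2$, call the $p-1$ vertices following $u$ its {\it head}. Heads contain neither $u$ nor $y$.

If no two heads are anticomplete, then by Theorem~\ref{thm:hit} all heads are met by a set $X'$ that avoids $u,y$ and has $\alpha(X')\le c(r,p,2)$. The set $X=X_0\cup X_v\cup X'\cup\{v\}$ then separates $u$ from $y$ and has $\alpha(X)\le b$. This is impossible, since both $u$ and $y$ lie in $\beta(X)$.

So there are two paths with anticomplete heads. Go from $y$ to $u$ along one and return along the other. In this walk every $p$ consecutive vertices form an induced path. The walk contains the neighbour $u$ of $v$. Its first and last $p$ vertices are within distance $p-1$ of $y$, so they are not adjacent to $v$. This contradicts Claim~\ref{cl:walk}.

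Thus, for every vertex $v$ of $G_1$, all $b$-wild neighbours of $v$ outside $X_0$ belong to $X_v$. Since $\alpha(X_v\cup\{v\})\le b$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:main}
For a hereditary class $\mathcal X$ defined by a finite set $F$ of forbidden induced subgraphs, the following statements are equivalent.
\begin{itemize}
\item[(i)] $\mathcal X$ contains $n$-arrays for only finitely many $n$.
\item[(ii)] For every $r$, the graphs in $\mathcal X$ with no induced $K_{r,r}$ and no induced $r$-wall have bounded tree-independence number.
\end{itemize}
\end{theorem}

\begin{proof}
If (ii) holds, then $\mathcal X$ is clean by Ramsey's Theorem, and (i) follows from Theorem~\ref{thm:clean}.

Assume (i), and let $G\in\mathcal X$ have no induced $K_{r,r}$ or $r$-wall. In what follows, `bounded' means bounded in terms of $F$ and $r$. Let $H\in F$. If every component of $H$ had sufficiently many pairwise anticomplete induced copies in $G$, then $G$ would contain an induced $H$ by Lemma~\ref{lem:kst}(b). So, by Theorem~\ref{thm:hit}, all induced copies of some component of $H$ are met by a set of bounded independence number. Deleting these sets for all $H\in F$ decreases $\ta(G)$ by a bounded amount. We may therefore assume that every member of $F$ has a component that is not an induced subgraph of $G$.

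Let $b$ be the constant from Lemma~\ref{lem:wild}, and let $\omega$ be the corresponding constant from Lemma~\ref{lem:transfer}. By Theorem~\ref{thm:clean}, the class $\mathcal X$ is clean. Hence there is a bounded $w$ such that every induced subgraph of $G$ of clique number at most $\omega$ has tree-width less than $w$. Let $k$ be given by Lemma~\ref{lem:transfer} for $b$ and $w$. By Lemmas~\ref{lem:wild} and~\ref{lem:transfer}, $G$ has no $k$-linked set, and so $\ta(G)\le9k$ by Lemma~\ref{lem:linked}.
\end{proof}

Theorems~\ref{thm:clean} and~\ref{thm:single} make the condition explicit for one forbidden graph.

\begin{cor}\label{cor:single}
The class of $H$-free graphs satisfies (ii) if and only if every component of $H$ is a subdivided star.
\end{cor}

\section{Discussion}
\label{sec:dis}

We first relate Theorem~\ref{thm:main} to the results that motivated it. Every component of a tripod is a subdivided star, and every sufficiently large subdivided wall contains a given tripod. So Corollary~\ref{cor:single}, with $H$ a tripod, is the theorem of Hajebi and Spirkl \cite{HS}. If we also forbid a complete graph and the line graph of a tripod, we obtain the sufficiency part of the dichotomy in \cite{LR}. The finiteness of $F$ cannot be dropped, because the classes constructed in \cite{CT} satisfy (i) but not (ii).

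The maximum weight independent set problem can be solved in polynomial time for graphs of bounded tree-independence number \cite{DFGKM,DMS}. This now applies to all classes in statement (ii) and in Corollary~\ref{cor:conj}.

Theorem~\ref{thm:menger} also has a consequence for induced paths. In graphs of bounded degree, any $k$ disjoint $A$-$B$-paths guarantee $\Omega(k)$ pairwise anticomplete ones \cite{GKL,HNST}. Hence a $K_{1,d}$-free graph has either $k$ pairwise anticomplete $A$-$B$-paths or a set of independence number $O(k)$ meeting all $A$-$B$-paths. The dependence on $k$ is optimal. Similarly, Theorem~\ref{thm:star} is optimal up to the logarithmic factor. The dependence on $d$ in our proofs, however, is poor.

\begin{problem}
Does Theorem~\ref{thm:menger} hold with $C$ bounded by a polynomial in $d$?
\end{problem}

Finally, Gartland and Lokshtanov conjectured that graphs excluding a planar induced minor have balanced separators dominated by a bounded number of vertices (see \cite{CMPR}). Corollary~\ref{cor:conj} confirms this for $K_{1,d}$-free graphs. We do not settle the general case, since Lemmas~\ref{lem:deg} and~\ref{lem:frac} both rely on the absence of large induced stars.

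\end{document}
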